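\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper, margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{question}{Higher Rank Schoen--Li--Wang Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathrm{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cl}{\overline{\mathfrak{a}^{+}}}
\newcommand{\bK}{\boldsymbol{K}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}
\title{Harmonic quasi-isometric embeddings of symmetric spaces of equal rank}
\author{Claude}
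\date{Autonomous unpublished manuscript}

\begin{abstract}
We study harmonic representatives of quasi-isometric embeddings between symmetric spaces of non-compact type. In rank one, their existence is the Schoen--Li--Wang conjecture, proved by Markovic, Lemm--Markovic and Benoist--Hulin. Our main result extends this theorem to every rank: if $X$ is irreducible and $Y$ has the same rank as $X$, then every quasi-isometric embedding $X\to Y$ lies at finite distance from exactly one harmonic map. No equivariance and no regularity at infinity are required. Neither hypothesis can be dropped. In particular, we construct quasi-isometric embeddings of $\Hy^{2}\times\Hy^{2}$ into $\SL_{3}(\R)/\SO(3)$ which are not at finite distance from any harmonic map. The proof replaces the embedding by linear model maps at infinity, and classifies the linear data of these models.
\end{abstract}

\maketitle

\section{Introduction}

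Let $X$ and $Y$ be Riemannian manifolds. A smooth map $h:X\to Y$ is \emph{harmonic} if its tension field
\[
\tau(h)=\tr\nabla dh
\]
vanishes. When the two manifolds are closed and $Y$ is negatively curved, each homotopy class contains a harmonic map \cite{ES}, and this map is essentially unique \cite{Har}.

For non-compact simply connected spaces, homotopy classes are replaced by classes of maps at \emph{finite distance} from each other, meaning that $\sup_{x}d(f(x),h(x))<\infty$. The most studied classes are those of quasi-isometric embeddings. Given $\lambda\geq1$, we call $f:X\to Y$ a \emph{$\lambda$-quasi-isometric embedding} if, for all $x,x'\in X$,
\[
\lambda^{-1}d(x,x')-\lambda\leq d(f(x),f(x'))\leq\lambda d(x,x')+\lambda .
\]
Schoen \cite{Sch} conjectured that every quasi-isometry of the hyperbolic plane has a harmonic representative. Li and Wang \cite{LW} extended the conjecture to symmetric spaces of rank one, and proved uniqueness. After the work of Li and Tam \cite{LT} on maps with $C^{1}$ boundary values, existence was proved for real hyperbolic spaces by Markovic \cite{Mar15,Mar17} and Lemm--Markovic \cite{LM}. Benoist and Hulin \cite{BH17} then proved it for all quasi-isometric embeddings between symmetric spaces of rank one. There are extensions to pinched Hadamard manifolds \cite{BH21} and to Gromov hyperbolic targets \cite{SW}. More recently, Riestenberg and Smillie \cite{RS} found a general sufficient condition for existence, called \emph{stability}, and applied it to certain maps from rank one spaces into spaces of higher rank.

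The picture changes when the \emph{domain} has higher rank. If $\operatorname{rank}Y>\operatorname{rank}X$, there are easy counterexamples (Proposition \ref{prop:rank}), so the natural setting is that of equal ranks. A quasi-isometry of an irreducible space of higher rank is at finite distance from an isometry \cite{KL,EF}. Fisher and Whyte \cite{FW} proved a similar statement for embeddings in equal rank, provided that every linear map between maximal flats which takes walls to walls is conformal. They also discovered that rigidity fails in general: for example, $\SL_{r+1}(\R)/\SO(r+1)$ embeds quasi-isometrically into $\mathrm{Sp}_{2r}(\R)/\mathrm{U}(r)$. Such embeddings can depend on an arbitrary Lipschitz function (Proposition \ref{prop:flexible}). This leads to the following problem which, to our knowledge, was open outside the rank one case and the rigid cases.

\begin{question}
Is every quasi-isometric embedding between symmetric spaces of non-compact type and of equal rank at finite distance from a harmonic map?
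\end{question}

We show that the answer is positive for every irreducible domain.

\begin{thm}\label{thm:main}
Let $X$ and $Y$ be symmetric spaces of non-compact type and of equal rank, with $X$ irreducible. Then every $\lambda$-quasi-isometric embedding $f:X\to Y$ is at finite distance from a unique harmonic map $h:X\to Y$. The distance between $f$ and $h$ is bounded in terms of $X$, $Y$ and $\lambda$.
\end{thm}

For reducible domains the answer is negative. Whatever the curvatures of the two factors, there is a quasi-isometric embedding $\Hy^{2}\times\Hy^{2}\to\SL_{3}(\R)/\SO(3)$ with no harmonic representative (Proposition \ref{prop:reducible}). As a consequence of uniqueness, the symmetries which an embedding has up to a bounded error can all be made exact:

\begin{cor}\label{cor:equiv}
Let $X,Y,f,h$ be as in Theorem \ref{thm:main}. If $\gamma$ and $\gamma'$ are isometries of $X$ and $Y$ such that $f\circ\gamma$ and $\gamma'\circ f$ are at finite distance, then $h\circ\gamma=\gamma'\circ h$.
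\end{cor}

Our strategy is taken from Usula's work on biharmonic maps between conformally compact manifolds \cite{Usu}. There, a map is replaced at each boundary point by a linear \emph{model map} between hyperbolic half-spaces. The problem for the models is solved by linear algebra, and the non-positive curvature of the target carries the conclusion to the interior. We follow the same three steps. Since our maps have no boundary regularity, in \S\ref{sec:maps} we obtain the models by two successive blow-ups, at almost every point of an asymptotic cone. In \S\ref{sec:model} we classify their linear data, and deduce that Busemann functions increase along every model in the direction followed by Brownian motion. In \S\ref{sec:proof} we integrate this information and apply the maximum principle.

The use of asymptotic cones, and the principle that walls go to walls, come from \cite{KL,FW}. The inequality that we obtain (Proposition \ref{prop:drift}) is a form of the stability condition of \cite{RS}. The passage from such an inequality to a harmonic map is due to Riestenberg and Smillie, building on \cite{BH17}, and we include a proof in our setting for completeness. The new point is that the inequality holds automatically under the hypotheses of Theorem \ref{thm:main}.

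\section{The geometry at infinity}\label{sec:background}

\subsection{Symmetric spaces}

From now on $X=G/K$ and $Y$ are symmetric spaces of non-compact type, of rank $r$ unless stated otherwise. We refer to \cite{Hel} for the structure theory. Let $o\in X$ be the base point and $e^{\fa}o$ a maximal flat, so that $\fa$ is a Euclidean space with norm $|\cdot|$. We denote by $\Phi\subset\fa^{*}$ the restricted roots, by $m_{\alpha}$ their multiplicities, and by $W$ the Weyl group. The hyperplanes $\ker\alpha$ are the \emph{walls}. Fix an open Weyl chamber $\fa^{+}$, with positive roots $\Phi^{+}$. Let $N$ and $\overline{N}$ be the unipotent groups generated by the positive and the negative root spaces. The analogous objects for $Y$ carry the subscript $Y$.

Let $H_{\rho}\in\fa^{+}$ be the unit vector in the direction dual to $\rho=\frac{1}{2}\sum_{\alpha\in\Phi^{+}}m_{\alpha}\alpha$. If $\Phi$ has type $A_{r}$, all multiplicities agree, so all simple roots take the same value on $H_{\rho}$.

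Every $y\in X$ can be written as $ke^{v(y)}o$, with $k\in K$ and a unique $v(y)\in\cl$. The Laplacian of $d(o,\cdot)$ at $y\neq o$ is at least $2\rho(v(y))/|v(y)|$. Hence there is $c_{0}>0$ such that, weakly on $X$,
\begin{equation}
\Delta d(o,\cdot)\geq c_{0}.\label{eq:lap}
\end{equation}
Our sign convention is $\Delta=\tr\nabla d$.

Denote by $\sigma_{x,\ell}$ the harmonic measure of the ball $B(x,\ell)$ seen from its center. These measures are permuted by $G$, and $\sigma_{o,\ell}$ is $K$-invariant. If $B_{t}$ is Brownian motion on $X$, then $v(B_{t})/t$ converges almost surely to a positive multiple of $H_{\rho}$ \cite{MM,ABJ}. Evaluating at exit times and using bounded convergence, we get
\begin{equation}
\int|v(y)-\ell H_{\rho}|\,d\sigma_{o,\ell}(y)=o(\ell)\qquad\text{as }\ell\to\infty.\label{eq:lln}
\end{equation}

For $n,n'\in\overline{N}$ and $v,v'\in\fa$, set
\[
\delta(nv,n'v')=\lim_{t\to\infty}t^{-1}d\big(ne^{tv}o,n'e^{tv'}o\big).
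\]
We write $nv=n'v'$ when this number is zero, that is, when the two rays stay at bounded distance. Only finitely many of the flats $ne^{\fa}o$ will be needed.

\begin{lem}\label{lem:Gamma}
There is a finite set $\Gamma\subset\overline{N}$, containing the identity $e$, such that:
\begin{enumerate}
\item $nv=v$ for all $n\in\Gamma$ and $v\in-\cl$;
\item for every $\alpha\in\Phi^{+}$ there is $u_{\alpha}\in\Gamma$ such that $u_{\alpha}v=v'$ if and only if $v=v'$ and $\alpha(v)\leq0$;
\item there are elements $n_{w}\in\Gamma$, indexed by $w\in W$, such that for $v,v'\in\cl$ we have $n_{w}v=n_{w'}v'$ if and only if $wv=w'v'$.
\end{enumerate}
\end{lem}

\begin{proof}
Property (1) holds for all $n\in\overline{N}$, because $e^{-tv}ne^{tv}$ is bounded for $t\geq0$ and $v\in-\cl$.

For (2), take $u_{\alpha}=\exp U$ with $0\neq U\in\fg_{-\alpha}$. The projection $X=\overline{N}e^{\fa}o\to\fa$ is $1$-Lipschitz, so $u_{\alpha}v=v'$ forces $v=v'$. Moreover, $e^{-tv}u_{\alpha}e^{tv}=\exp(e^{t\alpha(v)}U)$ is bounded exactly when $\alpha(v)\leq0$.

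For (3), let $P$ be the minimal parabolic subgroup containing $N$, and choose representatives $\dot{w}\in K$ of the elements of $W$. Since $\overline{N}P$ is open and dense in $G$, there is $g\in G$ with $g\dot{w}\in n_{w}P$, $n_{w}\in\overline{N}$, for all $w$. For $v\in\cl$, the ray $n_{w}e^{tv}o$ is then at bounded distance from $ge^{t\,wv}o$.
\end{proof}

\subsection{Busemann functions}

Let $Z$ be a complete CAT(0) space \cite{BrH}. The Busemann function of a unit speed ray $\gamma$ is $b(z)=\lim_{t\to\infty}(d(z,\gamma(t))-t)$. It is convex and $1$-Lipschitz, and up to an additive constant it depends only on the endpoint $\xi$ of $\gamma$. We allow such constants. The function $t\mapsto d(z,\gamma(t))^{2}-t^{2}$ is convex with asymptotic slope $2b(z)$, and this gives
\begin{equation}
0\leq d(z,\gamma(t))-t-b(z)\leq\frac{d(z,\gamma(0))^{2}}{2t}.\label{eq:bus}
\end{equation}
These inequalities are scale invariant and pass to ultralimits. Therefore, an ultralimit of rescaled Busemann functions, normalized to vanish at the base points, is a Busemann function.

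The asymptotic slope of $b$ along a unit speed ray with endpoint $\eta$ is $-\cos\angle(\eta,\xi)$, where $\angle$ is the Tits angle \cite{KLM}. We also use Reshetnyak's quadrilateral inequality \cite[\S2.1]{KS}:
\begin{equation}
d(p',q)^{2}+d(p,q')^{2}\leq d(p,q)^{2}+d(p',q')^{2}+2\,d(p,p')\,d(q,q').\label{eq:quad}
\end{equation}

\subsection{Buildings}

By a \emph{building of type $Y$} we mean a Euclidean building of rank $r$ with Weyl group $W_{Y}$, in the sense of Kleiner and Leeb. We need the following facts from \cite[\S\S3--5]{KL}.
\begin{enumerate}
\item[(B1)] Asymptotic cones of $Y$ are buildings of type $Y$. So are ultralimits of rescalings of buildings of type $Y$.
\item[(B2)] In a building of type $Y$, every isometrically embedded copy of $\R^{r}$ is an apartment.
\item[(B3)] The Tits boundary of a building of type $Y$ is a spherical building, modelled on the unit sphere of $\fa_{Y}$ with the action of $W_{Y}$. Boundaries of apartments are apartments.
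\item[(B4)] A spherical building is CAT(1), and any two of its cells lie in an apartment. Two apartments meet in a subcomplex, and there is an isomorphism between them fixing this subcomplex. The link of a cell of codimension two is a metric graph in which every locally injective closed path has length at least $2\pi$.
\end{enumerate}

\subsection{Harmonic maps}

If $h$ is a harmonic map into $Y$, then the composition of a convex function with $h$ is subharmonic. If $f$ is another smooth map, then $\Delta d(f,h)\geq-|\tau(f)|$ weakly \cite{SY}. We also record a gradient estimate.

\begin{lem}\label{lem:grad}
For every $s>0$ there is a constant $C_{s}$ such that, for every harmonic map $h:\overline{B}(x,s+2)\to Y$ and every $p\in Y$,
\[
\sup_{B(x,s)}|dh|^{2}\leq C_{s}\Big(\int d(h,p)^{2}\,d\sigma_{x,s+2}-d(h(x),p)^{2}\Big).
\]
\end{lem}

\begin{proof}
The Bochner formula gives $\Delta|dh|^{2}\geq-C|dh|^{2}$. By the mean value inequality, the left-hand side is at most a constant times $\int_{B(x,s+1)}|dh|^{2}$. Now apply Green's formula to the inequality $\Delta d(h,p)^{2}\geq2|dh|^{2}$. The Green function of $B(x,s+2)$ with pole at $x$ has a positive lower bound on $B(x,s+1)$, and the claim follows.
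\end{proof}

Together with elliptic regularity, this shows that locally uniformly bounded sequences of harmonic maps subconverge smoothly to harmonic maps.

\section{Quasi-isometric embeddings and their models}\label{sec:maps}

\subsection{A flexible family}

The following variant of the construction in \cite{FW} is not used in the proofs. It shows that Theorem \ref{thm:main} applies to infinite-dimensional families of maps.

\begin{prop}\label{prop:flexible}
Let $X=\SL_{3}(\R)/\SO(3)$, and let $Y$ be the symmetric space of $\SO(2,4)$. To each smooth Lipschitz function $\varphi:\R\to\R$ one can associate a quasi-isometric embedding $f_{\varphi}:X\to Y$, in such a way that no two of these maps are at finite distance.
\end{prop}

\begin{proof}
The roots of $Y$ are $\pm\epsilon_{i}$, of multiplicity two, and $\pm\epsilon_{1}\pm\epsilon_{2}$, of multiplicity one. Choose $U_{i}\in\fg_{\epsilon_{i}}$ with $[U_{1},U_{2}]\neq0$, and $0\neq V\in\fg_{\epsilon_{1}}$ with $[V,U_{2}]=0$. Let $S$ be the connected group generated by $\fa_{Y},U_{1},U_{2}$, and let $S'$ be generated by $S$ and $V$. Then $S\cong Ne^{\fa}$, so $S$ with a left-invariant metric is bi-Lipschitz to $X$.

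Write elements of $S'$ as $ne^{v}$, with $n$ unipotent. In each of $S$, $S'$ and $Y$, the distance of $ne^{v}$ from the base point is comparable to $|v|+\log(1+|\log n|)$, up to an additive constant. Indeed, the upper bound follows by conjugating $n$ with a contracting element of $e^{\fa_{Y}}$, and the lower bound follows by looking at matrix norms. Thus $S\to S'\to Y$ are quasi-isometric embeddings.

Let $x(ne^{v})$ be the $U_{1}$-coordinate of $\log n$, and set $\Theta_{\varphi}(s)=\exp(\varphi(x(s))V)\,s$ on $S'$. In the left-invariant trivialization, $d\Theta_{\varphi}$ differs from the identity by $\varphi'(x)\,e^{-\epsilon_{1}(v)}dx\otimes V$. This is bounded, because $e^{-\epsilon_{1}(v)}dx$ is left-invariant. Since $\Theta_{\varphi}^{-1}=\Theta_{-\varphi}$, the map $\Theta_{\varphi}$ is bi-Lipschitz. Let $f_{\varphi}$ be the composition of $\Theta_{\varphi}|_{S}$ with $S'\to Y$. If $\varphi(x)\neq\tilde{\varphi}(x)$, the distance between $f_{\varphi}$ and $f_{\tilde{\varphi}}$ tends to infinity when $x$ is fixed and $\epsilon_{1}(v)\to-\infty$.
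\end{proof}

\subsection{Model maps}

A model map is a linear map on each of the flats of Lemma \ref{lem:Gamma}, together with a Busemann function which is linear along it.

\begin{defn}\label{def:model}
A \emph{$\lambda$-model} consists of a building $Z$ of type $Y$, a Busemann function $\beta$ on $Z$, an inner product $Q$ on $\fa$, a linear form $\chi\in\fa^{*}$, and isometric embeddings $\psi_{n}:(\fa,Q)\to Z$ for $n\in\Gamma$, such that $\beta\circ\psi_{n}=\chi$ and
\begin{equation}
\lambda^{-1}\delta(nv,n'v')\leq d(\psi_{n}(v),\psi_{n'}(v'))\leq\lambda\,\delta(nv,n'v')\label{eq:model}
\end{equation}
for all $n,n'\in\Gamma$ and $v,v'\in\fa$. We call $(Q,\chi)$ the \emph{linear data} of the model.
\end{defn}

Models arise as follows. Let $f_{j}:X\to Y$ be continuous $\lambda$-quasi-isometric embeddings. Let $b_{j}$ be Busemann functions on $Y$ with $b_{j}(f_{j}(o))=0$, and let $t_{j}\to\infty$. Fix a non-principal ultrafilter $\omega$ on $\mathbb{N}$. Let $Y_{\omega}$ be the ultralimit of the pointed spaces $(Y,t_{j}^{-1}d,f_{j}(o))$, and let $b_{\omega}$ be the ultralimit of the functions $t_{j}^{-1}b_{j}$. For a sequence $k=(k_{j})$ in $\bK=K^{\mathbb{N}}$, define
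\[
f_{k}(v)=\big[f_{j}(k_{j}e^{t_{j}v}o)\big]\in Y_{\omega},\qquad F_{k}=b_{\omega}\circ f_{k}.
\]
Each $f_{k}:\fa\to Y_{\omega}$ is a $\lambda$-bi-Lipschitz embedding.

We equip $\bK$ with the Loeb measure associated to $\omega$ and the Haar probability measure of $K$ \cite{Loe}. This is a countably additive probability measure, invariant under right multiplication by any element of $\bK$. If $g_{j}$ are uniformly bounded Borel functions on $K$, then $k\mapsto\lim_{\omega}g_{j}(k_{j})$ is measurable, with integral $\lim_{\omega}\int_{K}g_{j}$.

\begin{prop}\label{prop:models}
For almost every $v_{0}\in\fa^{+}$ and almost every $k\in\bK$, the function $F_{k}$ is differentiable at $v_{0}$, and there is a $\lambda$-model whose linear form $\chi$ is $dF_{k}(v_{0})$.
\end{prop}

\begin{proof}
Call $(k,v_{0})$ \emph{regular} if $F_{k}$ is differentiable at $v_{0}$ and there is a norm $\|\cdot\|$ on $\fa$ such that
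\[
\lim_{s\to0^{+}}s^{-1}d\big(f_{k}(v_{0}+sv),f_{k}(v_{0}+sv')\big)=\|v-v'\|\qquad\text{for all }v,v'\in\fa.
\]
By the theorems of Rademacher and Kirchheim \cite{Kir}, for each $k$ this holds for almost every $v_{0}$. The functions $F_{k}(v)$ and $d(f_{k}(v),f_{k}(v'))$ are measurable in $k$ and Lipschitz in $v,v'$. Regularity can therefore be tested on rational $s,v,v'$, and the set of regular pairs is measurable. By Fubini's theorem, almost every $v_{0}\in\fa^{+}$ has the property that $(k,v_{0})$ is regular for almost every $k$. Fix such a point $v_{0}$.

For $n\in\Gamma$, the elements $n_{j}=e^{t_{j}v_{0}}ne^{-t_{j}v_{0}}$ converge to $e$. Write $n_{j}=\kappa_{j}p_{j}$, with $\kappa_{j}\in K$ and $p_{j}\in e^{\fa}N$, and set $k^{n}=(k_{j}\kappa_{j})$. The map $k\mapsto k^{n}$ preserves the measure. Hence, for almost every $k$, all the pairs $(k^{n},v_{0})$ with $n\in\Gamma$ are regular. Fix such a $k$.

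We have $p_{j}\to e$, and conjugation by $e^{-u}$ does not expand $e^{\fa}N$ when $u\in\cl$. So $d(n_{j}e^{u}o,\kappa_{j}e^{u}o)$ is bounded uniformly in $j$ and $u\in\cl$. It follows that, whenever $v_{0}+v\in\fa^{+}$,
\[
f_{k^{n}}(v_{0}+v)=\big[f_{j}(k_{j}e^{t_{j}v_{0}}\,ne^{t_{j}v}o)\big].
\]
Consequently, for small $v$ and $v'$,
\begin{equation}
\lambda^{-1}\delta(nv,n'v')\leq d\big(f_{k^{n}}(v_{0}+v),f_{k^{n'}}(v_{0}+v')\big)\leq\lambda\,\delta(nv,n'v').\label{eq:pre}
\end{equation}
In particular, all the maps $f_{k^{n}}$ send $v_{0}$ to the same point $y$.

We now blow up at $y$. Let $Z$ be the ultralimit of $(Y_{\omega},i\cdot d,y)$ as $i\to\infty$, and let $\beta$ be the ultralimit of $i\,(b_{\omega}-b_{\omega}(y))$. By (B1) and \eqref{eq:bus}, $Z$ is a building of type $Y$ and $\beta$ is a Busemann function. Set
\[
\psi_{n}(v)=\big[f_{k^{n}}(v_{0}+v/i)\big]\in Z.
\]
Since $\delta$ is homogeneous, \eqref{eq:pre} implies \eqref{eq:model}. By regularity, $\psi_{n}$ is an isometric embedding for some norm on $\fa$, and $\beta\circ\psi_{n}=dF_{k^{n}}(v_{0})$ is linear. By Lemma \ref{lem:Gamma}(1), all the $\psi_{n}$ agree on the open cone $-\fa^{+}$. So the norm and the linear form do not depend on $n$. Finally, the image of $\psi_{e}$ is convex in $Z$, hence CAT(0), and a CAT(0) normed space is Euclidean \cite[II.1.14]{BrH}.
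\end{proof}

\section{The model problem}\label{sec:model}

In this section we show that $\chi(H_{\rho})>0$ for every model, provided that $X$ is irreducible. The difficulty is that $Q$ need not be a multiple of the inner product of $\fa$, and the chamber $\fa^{+}$ can be obtuse with respect to $Q$.

\subsection{The linear data of a model}

Given $Q$, we write $(\cdot,\cdot)$ for the dual inner product on $\fa^{*}$.

\begin{defn}\label{def:adm}
A pair $(Q,\chi)$ is \emph{admissible} if:
\begin{enumerate}
\item[(i)] there is a linear isometry $(\fa,Q)\to\fa_{Y}$ which takes every wall of $X$ to a wall of $Y$;
\item[(ii)] $(\chi,\chi)=1$, and $(\chi,\alpha)\geq0$ for every $\alpha\in\Phi^{+}$;
\item[(iii)] if $r\geq3$, every dihedral angle of $\fa^{+}$ measured with $Q$ is at least the same angle measured with the metric of $X$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:adm}
The linear data of a model are admissible.
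\end{prop}

\begin{proof}
Let $\mathcal{B}$ be the Tits boundary of $Z$, and let $\xi\in\mathcal{B}$ be the center of $\beta$. Let $\Sigma$ be the $Q$-unit sphere of $\fa$. For $v\in\Sigma$, denote by $\partial\psi_{n}(v)$ the endpoint of the ray $t\mapsto\psi_{n}(tv)$. By (B2) and (B3), $\partial\psi_{n}$ is an isometry from $\Sigma$ onto an apartment $\mathcal{A}_{n}$ of $\mathcal{B}$. By \eqref{eq:model}, $\partial\psi_{n}(v)=\partial\psi_{n'}(v')$ if and only if $nv=n'v'$. Computing the slope of $\beta$ along these rays, we find
\begin{equation}
\chi(v)=-\cos\angle(\partial\psi_{n}(v),\xi)\qquad(v\in\Sigma,\ n\in\Gamma).\label{eq:slope}
\end{equation}

(i) There is nothing to prove if $r=1$. Let $r\geq2$ and $\alpha\in\Phi^{+}$. By Lemma \ref{lem:Gamma}(2), $\mathcal{A}_{e}\cap\mathcal{A}_{u_{\alpha}}$ is the hemisphere $\partial\psi_{e}(\{\alpha\leq0\})$. It is a subcomplex, so its boundary is a wall of $\mathcal{A}_{e}$. A chart for $\mathcal{A}_{e}$ gives the required isometry. The same conclusion holds for every $\mathcal{A}_{n}$. Indeed, the isomorphism $\mathcal{A}_{n}\to\mathcal{A}_{e}$ of (B4) agrees with $\partial\psi_{e}\circ\partial\psi_{n}^{-1}$ on an open set, and hence everywhere.

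(ii) Choose a chamber of $\mathcal{A}_{e}$, and an apartment containing this chamber and $\xi$. By \eqref{eq:slope}, $\chi$ agrees with a linear form of norm one on an open cone. Thus $(\chi,\chi)=1$.

Let $\nu\in\Sigma$ be the $Q$-normal to $\ker\alpha$ with $\alpha(\nu)>0$. Set $\nu_{0}=\partial\psi_{e}(\nu)$ and $\nu_{1}=\partial\psi_{u_{\alpha}}(\nu)$. We claim that $\angle(\nu_{0},\nu_{1})=\pi$. If $r=1$, this holds because $\nu_{0}\neq\nu_{1}$. If $r\geq2$, these points are the centers of two hemispheres with disjoint interiors, bounded by the same wall. Pick a point $p$ of this wall, interior to a cell of codimension one. The segments from $p$ to $\nu_{0}$ and $\nu_{1}$ have length $\pi/2$, are orthogonal to the wall, and enter two distinct chambers. These chambers lie in a common apartment. So the union of the two segments is a local geodesic of length $\pi$, and therefore a geodesic. This proves the claim.

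By \eqref{eq:slope}, $\nu_{0}$ and $\nu_{1}$ make the same angle with $\xi$. By the triangle inequality, this angle is at least $\pi/2$. Hence $\chi(\nu)\geq0$, which means that $(\chi,\alpha)\geq0$.

(iii) Let $\alpha,\alpha'$ be distinct simple roots. Denote by $\pi/m$ and $\theta$ the corresponding dihedral angles of $\fa^{+}$, for the metric of $X$ and for $Q$. The reflections associated to $\alpha,\alpha'$ generate a subgroup of $W$ of order $2m$. List its elements cyclically as $w_{1},\dots,w_{2m}$, so that consecutive elements differ by right multiplication by a generator. Set
\[
\mathcal{P}_{i}=\partial\psi_{n_{w_{i}}}(\Sigma\cap\cl).
\]
By (i), each $\mathcal{P}_{i}$ is a subcomplex of $\mathcal{B}$. By Lemma \ref{lem:Gamma}(3), all the $\mathcal{P}_{i}$ share the face $\{\alpha=\alpha'=0\}$, and consecutive ones meet exactly along a facet. Choose a cell of codimension two in the common face. In its link, each $\mathcal{P}_{i}$ determines an arc of length $\theta$. Consecutive arcs share an endpoint and no edge, so together they form a locally injective closed path. By (B4), $2m\theta\geq2\pi$.
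\end{proof}

\subsection{The model drift}

Admissibility leaves very few possibilities for $Q$. We call $Q$ \emph{conformal} if it is a multiple of the inner product of $\fa$.

\begin{lem}\label{lem:class}
Let $X$ be irreducible of rank $r\geq3$, and let $Q$ satisfy (i) and (iii). If $Q$ is not conformal, then $\Phi$ has type $A_{r}$ and, after rescaling $Q$, the simple roots in their natural order satisfy
\begin{equation}
(\alpha_{i},\alpha_{i})=1,\qquad(\alpha_{i},\alpha_{i+1})=-\tfrac{1}{2},\qquad(\alpha_{1},\alpha_{r})=\tfrac{1}{2},\label{eq:exotic}
\end{equation}
with all other products of simple roots equal to zero.
\end{lem}

\begin{proof}
By (i), we may regard each root of $X$ as a multiple of a root of $Y$. Two adjacent simple roots of $X$ span a plane containing at least three root lines, so they lie in the span of a single irreducible component of $\Phi_{Y}$. Therefore $\Phi_{Y}$ is irreducible. Since $r\geq3$, the root lines of $Y$ in any plane containing at least three of them form a pattern $A_{2}$ or $B_{2}$.

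Suppose first that $\Phi$ has type $B_{r}$, $C_{r}$, $BC_{r}$ or $F_{4}$. Then $\fa^{*}$ has a basis $e_{1},\dots,e_{r}$, orthonormal for the metric of $X$, such that all the vectors $e_{i}$ and $e_{i}\pm e_{j}$ are proportional to roots. The four lines spanned by $e_{i},e_{i}+e_{j},e_{j},e_{j}-e_{i}$ must form a pattern $B_{2}$, in which alternate lines are perpendicular. Hence $(e_{i},e_{j})=0$ and $(e_{i},e_{i})=(e_{j},e_{j})$, so $Q$ is conformal.

Now let $\Phi$ be simply laced, and write $q(\gamma)=(\gamma,\gamma)$. If $\gamma$, $\gamma'$ and $\gamma+\gamma'$ are roots, they are the sides of a triangle with three directions taken from $A_{2}$ or $B_{2}$. This triangle is equilateral or right isosceles. In other words,
\begin{equation}
\big(q(\gamma),q(\gamma'),q(\gamma+\gamma')\big)\text{ is proportional to }(1,1,1)\text{ or to a permutation of }(1,1,2).\label{eq:T}
\end{equation}
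For adjacent simple roots $\alpha,\alpha'$, the angle of the triangle between the sides $\alpha$ and $\alpha'$ is the dihedral angle of $\fa^{+}$. By (iii), it cannot be $\pi/4$, so $q(\alpha)=q(\alpha')$. We can thus normalize $q=1$ on all simple roots, and then $(\alpha,\alpha')\in\{-\frac{1}{2},0\}$ for adjacent simple roots. For non-adjacent simple roots, (iii) gives $(\alpha,\alpha')\geq0$.

Every edge of the Dynkin diagram is the first edge of a path $\alpha,\alpha',\alpha''$, for a suitable orientation. If $(\alpha,\alpha')=0$, then $q(\alpha+\alpha')=2$, and \eqref{eq:T} gives $q(\alpha+\alpha'+\alpha'')=1$. On the other hand,
\[
q(\alpha+\alpha'+\alpha'')=3+2(\alpha,\alpha'')+2(\alpha',\alpha'')\geq2.
\]
This contradiction shows that adjacent simple roots always have product $-\frac{1}{2}$. Comparing with the standard form, for which all roots have length one, we obtain for every positive root $\gamma=\sum_{i}\gamma_{i}\alpha_{i}$
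\begin{equation}
q(\gamma)=1+2\sum\gamma_{i}\gamma_{j}(\alpha_{i},\alpha_{j}).\label{eq:q}
\end{equation}
Here the sum is over unordered pairs of distinct non-adjacent simple roots, and all its terms are non-negative.

If $\gamma$ is not the highest root, then $\gamma+\alpha$ is a root for some simple root $\alpha$. By \eqref{eq:q}, $q(\gamma+\alpha)\geq q(\gamma)\geq1=q(\alpha)$. In \eqref{eq:T} the smallest value occurs at least twice, so $q(\gamma)=1$.

In types $D$ and $E$, the sum of all simple roots is a root which is not the highest one. So all the products in \eqref{eq:q} vanish, and $Q$ is conformal. In type $A_{r}$, we apply the same reasoning to $\alpha_{1}+\dots+\alpha_{r-1}$ and $\alpha_{2}+\dots+\alpha_{r}$. Only the product $(\alpha_{1},\alpha_{r})$ can survive in \eqref{eq:q}. By \eqref{eq:T}, the highest root has $q\in\{1,2\}$, so this product is $0$ or $\frac{1}{2}$.
\end{proof}

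\begin{prop}\label{prop:positive}
Let $X$ be irreducible. For every $\lambda$ there is $c>0$ such that $\chi(H_{\rho})\geq c$ for every $\lambda$-model.
\end{prop}

\begin{proof}
For a $\lambda$-model, the norm of $Q$ lies between $\lambda^{-1}|\cdot|$ and $\lambda|\cdot|$. The admissible pairs satisfying these bounds form a compact set. By Proposition \ref{prop:adm}, it is enough to prove that $\chi(H_{\rho})>0$ for each admissible pair. Let $\chi^{\sharp}$ be the vector $Q$-dual to $\chi$. By (ii), it is a non-zero element of $\cl$, and $\chi(H_{\rho})=Q(\chi^{\sharp},H_{\rho})$.

If $Q$ is conformal, the claim holds because any two vectors of $\cl$ make an angle at most $\pi/2$, and $H_{\rho}$ is an interior point. This covers $r=1$.

Let $r=2$. The same argument works if the $Q$-angle $\theta$ of the sector $\fa^{+}$ is at most $\pi/2$. Assume that $\theta>\pi/2$. The walls of $X$ cut a half-plane into at least three sectors. By (i), their angles are multiples of $\pi/p$, for one value $p\in\{3,4,6\}$. The only possibility is that there are three sectors, with angles $2\pi/3$, $\pi/6$, $\pi/6$. Then $\Phi=A_{2}$. The $Q$-reflection in the bisector of $\fa^{+}$ exchanges $\ker\alpha_{1}$ with $\ker\alpha_{2}$ and preserves $\ker(\alpha_{1}+\alpha_{2})$, so it exchanges $\alpha_{1}$ with $\alpha_{2}$. Since $\alpha_{1}(H_{\rho})=\alpha_{2}(H_{\rho})$, the vector $H_{\rho}$ lies on the bisector. Its angle with $\chi^{\sharp}$ is therefore at most $\pi/3$.

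If $r\geq3$, by Lemma \ref{lem:class} it remains to consider the form \eqref{eq:exotic}. Define
\[
c_{i}=i(r+1-i)-\frac{r}{2}\qquad(0\leq i\leq r+1).
\]
Then $c_{i}>0$ for $1\leq i\leq r$, while $c_{0}=-c_{r}$ and $c_{r+1}=-c_{1}$. For $\eta=\sum_{i=1}^{r}c_{i}\alpha_{i}$, we get
\[
(\eta,\alpha_{i})=c_{i}-\tfrac{1}{2}(c_{i-1}+c_{i+1})=1\qquad(1\leq i\leq r).
\]
All simple roots take the same positive value on $H_{\rho}$, so $H_{\rho}$ is a positive multiple of the vector $Q$-dual to $\eta$. Thus $\chi(H_{\rho})$ is a positive multiple of $\sum_{i}c_{i}(\chi,\alpha_{i})$. This sum is positive by (ii).
\end{proof}

\begin{rem}
This proposition is the only step in the proof of Theorem \ref{thm:main} which uses irreducibility. Its conclusion also holds whenever $X$ and $Y$ have the same number of walls, because $\fa^{+}$ is then $Q$-isometric to a Weyl chamber of $Y$. Theorem \ref{thm:main} is therefore valid in that case too.
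\end{rem}

\subsection{Two counterexamples}

In both of the following examples, a Busemann function decreases along Brownian paths. The first one is elementary, and shows that the condition on the ranks is needed.

\begin{prop}\label{prop:rank}
Suppose that $Y$ contains a totally geodesic copy of $X\times\R$. Then $f(x)=(x,d(o,x))$ is a quasi-isometric embedding which is not at finite distance from a harmonic map.
\end{prop}

\begin{proof}
The Busemann function $b$ of the ray $t\mapsto(o,t)$ satisfies $b\circ f=-d(o,\cdot)$. For a harmonic map $h$ at finite distance from $f$, the subharmonic function $b\circ h$ would tend to $-\infty$ at infinity. This contradicts the maximum principle.
\end{proof}

If $X$ is a product of two hyperbolic planes, the chamber can have $Q$-angle $2\pi/3$ while $H_{\rho}$ is close to one of its sides. This is the source of the second example.

\begin{prop}\label{prop:reducible}
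Let $X$ be the product of two hyperbolic planes of arbitrary curvatures $-\kappa_{1}$ and $-\kappa_{2}$, and let $Y=\SL_{3}(\R)/\SO(3)$. There is a quasi-isometric embedding $X\to Y$ which is not at finite distance from a harmonic map.
\end{prop}

\begin{proof}
Use upper half-plane coordinates $z_{i}=x_{i}+\sqrt{-1}\,y_{i}$, and write $Y=\mathrm{PGL}_{3}(\R)/\mathrm{PO}(3)$. We start from a homogeneous embedding of the kind studied in \cite{FW,Ngu}. Let $f_{0}(z_{1},z_{2})$ be the class of
\[
s=\begin{pmatrix}y_{1} & 0 & x_{1}\\
0 & y_{2} & x_{2}\\
0 & 0 & 1
\end{pmatrix}.
\]
This map comes from a homomorphism defined on the product of two affine groups. The distance of $[s]$ from the base point is comparable to $\log\|s\|+\log\|s^{-1}\|$. The same formula holds in each hyperbolic plane for the block $s_{i}=\left(\begin{smallmatrix}y_{i} & x_{i}\\ 0 & 1\end{smallmatrix}\right)$. Since $\|s^{\pm1}\|$ is comparable to $\max_{i}\|s_{i}^{\pm1}\|$, and all these norms are at least one, $f_{0}$ is a quasi-isometric embedding.

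The function $b([s])=\log|s^{-1}e_{1}|+\frac{1}{3}\log|\det s|$ is convex and Lipschitz on $Y$, and
\[
b\circ f_{0}=-\tfrac{2}{3}\log y_{1}+\tfrac{1}{3}\log y_{2}.
\]

We now distort the second factor. For $0<\varepsilon<\frac{1}{3}$, let $\mu$ be the $1$-periodic measure on $\R$ which gives mass one to $[0,1]$, and divides the mass of each triadic interval among its three thirds in the proportions $\varepsilon,1-2\varepsilon,\varepsilon$. Adjacent triadic intervals of equal length have comparable masses, so the distribution function of $\mu$ is quasisymmetric. Its Beurling--Ahlfors extension $g$ is a bi-Lipschitz map of the hyperbolic plane, and satisfies $\operatorname{Im}g(z)\leq\mu([x-y,x+y])$ \cite[Chapter IV]{Ahl}. Set
\[
a=-\frac{2\log\varepsilon+\log(1-2\varepsilon)}{3\log3}\geq1.
\]
The average of $\log\mu(I)$ over the triadic intervals $I\subset[0,1]$ of length $3^{-n}$ equals $a\log3^{-n}$. Treating $y\leq1$ and $y\geq1$ separately, we deduce that
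\[
\int_{0}^{1}\log\mu([x-y,x+y])\,dx\leq a\log y+C\qquad\text{for all }y>0.
\]
Choose $\varepsilon$ so small that $a\kappa_{2}>2\kappa_{1}$, and define $f(z_{1},z_{2})=f_{0}(z_{1},g(z_{2}))$.

Let $B_{t}$ be the diffusion on $X$ generated by $\Delta$, started with $x_{1}=0$, $y_{1}=y_{2}=1$ and $x_{2}$ uniform in $[0,1]$. Then $\mathbb{E}\log y_{i}(B_{t})=-\kappa_{i}t$. Moreover, $x_{2}(B_{t})$ modulo $1$ is uniform and independent of $y_{2}(B_{t})$. Hence
\[
\mathbb{E}\,b(f(B_{t}))\leq\tfrac{1}{3}(2\kappa_{1}-a\kappa_{2})t+C\longrightarrow-\infty.
\]
If $h$ were harmonic and at finite distance from $f$, then $b\circ h$ would be a subharmonic function of at most linear growth. So $\mathbb{E}\,b(h(B_{t}))$ would be non-decreasing in $t$. This is impossible, since $b\circ h-b\circ f$ is bounded.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We return to the original maps. In this section, $X$ is irreducible and $Y$ has the same rank.

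\begin{prop}\label{prop:drift}
For every $\lambda$ there is $\ell>0$ with the following property. For every continuous $\lambda$-quasi-isometric embedding $f:X\to Y$, every Busemann function $b$ on $Y$ and every $x\in X$,
\[
\int b\circ f\,d\sigma_{x,\ell}\geq b(f(x))+1.
\]
\end{prop}

\begin{proof}
By homogeneity, we may assume that $x=o$ and $b(f(o))=0$. Let $c$ be the constant of Proposition \ref{prop:positive}. We claim that for all sufficiently large $t$, uniformly in $f$ and $b$,
\begin{equation}
\int_{K}b\big(f(ke^{tH_{\rho}}o)\big)\,dk\geq\frac{ct}{2}.\label{eq:Kavg}
\end{equation}
Suppose that this fails for $f_{j}$, $b_{j}$ and $t_{j}\to\infty$. With the notation of \S\ref{sec:maps}, consider the Lipschitz function
\[
F(v)=\int_{\bK}F_{k}(v)\,dk\qquad(v\in\fa).
\]
Then $F(0)=0$ and $F(H_{\rho})\leq c/2$. By Propositions \ref{prop:models} and \ref{prop:positive} and dominated convergence, the derivative of $F$ in the direction $H_{\rho}$ is at least $c$ almost everywhere in $\fa^{+}$. By Fubini's theorem, $F(v+H_{\rho})\geq F(v)+c$ for almost every $v\in\fa^{+}$. Letting $v\to0$, we get $F(H_{\rho})\geq c$, a contradiction. This proves \eqref{eq:Kavg}.

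Since $\sigma_{o,\ell}$ is $K$-invariant and $b$ is $1$-Lipschitz, we obtain for large $\ell$
\[
\int b\circ f\,d\sigma_{o,\ell}=\iint b\big(f(ke^{v(y)}o)\big)\,dk\,d\sigma_{o,\ell}(y)\geq\frac{c\ell}{2}-\lambda\int|v(y)-\ell H_{\rho}|\,d\sigma_{o,\ell}(y)-\lambda.
\]
By \eqref{eq:lln}, the right-hand side exceeds $1$ when $\ell$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Existence.} By the usual center of mass smoothing \cite{BH17,BH21}, after moving $f$ a bounded distance and enlarging $\lambda$, we may assume that $f$ is smooth with $|df|\leq L$ and $|\tau(f)|\leq L$. The distance moved, the new $\lambda$ and $L$ depend only on $X$, $Y$ and the original $\lambda$. The same is true of the constants $C$ below. Let $\ell$ be given by Proposition \ref{prop:drift}.

For $R>0$, let $h_{R}:\overline{B}(o,R)\to Y$ be the harmonic map which agrees with $f$ on the boundary \cite{Ham}. Let $D$ be the maximum of $d(f,h_{R})$, attained at a point $x$. We will bound $D$ independently of $R$.

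By \eqref{eq:lap}, the function $d(f,h_{R})-Lc_{0}^{-1}(R-d(o,\cdot))$ is subharmonic, and it vanishes on the boundary. Hence $R-d(o,x)\geq c_{0}D/L$. We may assume that $D>\max\{1,L(\ell+2)/c_{0}\}$, so that $\overline{B}(x,\ell+2)\subset B(o,R)$.

Set $p=f(x)$ and $q=h_{R}(x)$. On $\overline{B}(x,\ell+2)$ we have $d(h_{R},p)\leq D+L(\ell+2)$, while $d(q,p)=D$. Lemma \ref{lem:grad} gives $|dh_{R}|^{2}\leq CD$ on $B(x,\ell)$, and therefore $d(h_{R},q)\leq C\sqrt{D}$ on $\overline{B}(x,\ell)$. For $y$ in this ball, \eqref{eq:quad} with $p'=f(y)$ and $q'=h_{R}(y)$ yields
\[
d(f(y),q)^{2}+d(p,h_{R}(y))^{2}\leq2D^{2}+C\sqrt{D}.
\]
We integrate against $\sigma_{x,\ell}$. Since $d(p,h_{R})^{2}$ is subharmonic, its integral is at least $D^{2}$. By the Cauchy--Schwarz inequality,
\[
\int d(f,q)\,d\sigma_{x,\ell}\leq\big(D^{2}+C\sqrt{D}\big)^{1/2}\leq D+\frac{C}{\sqrt{D}}.
\]
Let $b$ be the Busemann function of the ray from $p$ through $q$, so that $b(p)=0$. By \eqref{eq:bus}, $b\leq d(\cdot,q)-D$. Proposition \ref{prop:drift} now gives
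\[
1\leq\int b\circ f\,d\sigma_{x,\ell}\leq\frac{C}{\sqrt{D}}.
\]
Thus $D\leq C^{2}$. As $R\to\infty$, the maps $h_{R}$ subconverge to a harmonic map $h:X\to Y$ at uniformly bounded distance from $f$.

\emph{Uniqueness.} Let $h_{1},h_{2}$ be harmonic maps at finite distance from $f$, and suppose that $D=\sup d(h_{1},h_{2})>0$. Take a sequence of points along which the supremum is approached. Move these points to $o$ by isometries of $X$, and move their images under $h_{1}$ to a fixed point by isometries of $Y$. By Lemma \ref{lem:grad}, we can pass to a limit. We obtain two harmonic quasi-isometric embeddings, still denoted by $h_{1},h_{2}$, such that the subharmonic function $d(h_{1},h_{2})$ attains its maximum $D$. It is therefore constant.

Let $\gamma_{x}:\R\to Y$ be the unit speed geodesic with $\gamma_{x}(0)=h_{1}(x)$ and $\gamma_{x}(D)=h_{2}(x)$. Differentiating in $x$ along an orthonormal frame, we get Jacobi fields $J_{i}$ along $\gamma_{x}$. The second variation formula \cite{SY} reads
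\[
0=\Delta d(h_{1},h_{2})=\sum_{i}\int_{0}^{D}\Big(|\nabla_{t}J_{i}^{\perp}|^{2}-\langle R(J_{i},\dot{\gamma}_{x})\dot{\gamma}_{x},J_{i}\rangle\Big)\,dt.
\]
Both terms are non-negative. Moreover, $\langle J_{i},\dot{\gamma}_{x}\rangle$ is constant in $t$, because all the geodesics have unit speed. So each $J_{i}$ is parallel on $[0,D]$, and by analyticity on all of $\R$. It follows that every $\gamma_{x}$ stays at bounded distance from $\gamma_{o}$.

Let $b_{+}$ and $b_{-}$ be Busemann functions of the two ends of $\gamma_{o}$. By the flat strip theorem, $b_{+}+b_{-}$ is constant on the union of the lines $\gamma_{x}$, and in particular on the image of $h_{1}$. However, Proposition \ref{prop:drift}, applied to $h_{1}$ with its own quasi-isometry constant, gives a radius $\ell'$ such that
\[
\int(b_{+}+b_{-})\circ h_{1}\,d\sigma_{o,\ell'}\geq(b_{+}+b_{-})(h_{1}(o))+2.
\]
This contradiction shows that $D=0$.
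\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equiv}]
The maps $h\circ\gamma$ and $\gamma'\circ h$ are harmonic, and both are at finite distance from the quasi-isometric embedding $f\circ\gamma$. By Theorem \ref{thm:main}, they coincide.
\end{proof}

\end{document}
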